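\documentclass[11pt,a4paper]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\theoremstyle{plain}
\newtheorem{theorem}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lemma}[defi]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\scD}{\mathscr{D}}
\newcommand{\osc}{\mathfrak{o}}
\newcommand{\tD}{\widetilde{D}_t}
\newcommand{\tC}{\widetilde{C}^{1/2}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}

\title{\bfseries Physical Vacuum Problems for the Full Compressible Euler Equations: Weak--Strong Uniqueness of Lipschitz Solutions and Continuation Criteria}
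\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a Lipschitz solution of the non-isentropic compressible Euler equations with vacuum is unique and stable among all admissible weak solutions. The dimension and the adiabatic exponent are arbitrary, and neither regularity nor non-degeneracy is assumed at the vacuum boundary. In particular, the low-regularity well-posedness theorem of Liu and Luo for the physical vacuum holds unconditionally. We also remove the H\"older-$\frac12$ control of the acceleration from their continuation criterion.

The proofs rest on the observation that a Lipschitz velocity already forces the accelerated part of the boundary to be $C^{1,1/2}$ at almost every time. This allows the enthalpy to be continued into the vacuum with a negative sign.
\end{abstract}

\tableofcontents

\section{Introduction}
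An inviscid polytropic gas in $\R^d$, $d\ge1$, with density $\rho$, velocity $u$ and specific entropy $S$ obeys
\begin{equation}\label{euler}
\begin{cases}
\partial_t\rho+\Div(\rho u)=0,\\
\partial_t(\rho u)+\Div(\rho u\otimes u)+\nabla p=0,\\
\partial_t(\rho S)+\Div(\rho Su)=0,
\end{cases}
\qquad p=\rho^{\gamma}e^{S},\quad \gamma=1+\beta>1 .
\end{equation}
We consider flows which fill a bounded open set $\Omega_t$ and are surrounded by vacuum, and we write $\Gamma_t=\partial\Omega_t$. The vacuum is called \emph{physical} when the square of the sound speed is comparable to the distance to $\Gamma_t$. The boundary then moves with a finite, non-zero acceleration.

Liu and Luo \cite{LL} proved that the physical vacuum problem for \eqref{euler} is well-posed, in the sense of Hadamard, in weighted Sobolev spaces of low regularity. This paper strengthens the uniqueness, stability and continuation parts of their theory.

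\subsection{Backgrounds and Related Works}

\subsubsection{Physical vacuum problems}
When the sound speed is smooth across $\Gamma_t$, the boundary is not accelerated and symmetric hyperbolic theory applies \cite{MUK}. For isentropic flows in a physical vacuum, smooth three-dimensional solutions were constructed by {\sc Coutand and Shkoller} \cite{CS} and {\sc Jang and Masmoudi} \cite{JM}. {\sc Luo, Xin, and Zeng} \cite{LXZ} studied uniqueness of classical solutions with $C^2$ boundaries for $1<\gamma\le2$, by extending the solutions to $\R^3$ and using the relative entropy.

{\sc Ifrim and Tataru} \cite{IT} developed a low-regularity Eulerian theory for isentropic flows, and {\sc Liu and Luo} \cite{LL} extended it to \eqref{euler}. Their uniqueness theorems compare two solutions, both of which have a $C^1$ velocity, a non-degenerate boundary, and an acceleration which is H\"older continuous of order $\frac12$ at the boundary. The same H\"older norm enters their continuation criteria. For recent work on Strichartz estimates for the linearized irrotational problem, see {\sc Avadanei} \cite{Av}.

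\subsubsection{Weak--strong uniqueness}
Admissible weak solutions of the Euler equations are in general not unique \cite{CDK}. Away from vacuum, however, they coincide with a Lipschitz solution as long as the latter exists. This principle is due to {\sc Dafermos} \cite{Da} and {\sc DiPerna} \cite{Di}; see {\sc B\v{r}ezina and Feireisl} \cite{BF} for the full system.

{\sc Ghoshal, Jana, and Wiedemann} \cite{GJW} allowed vacuum in a strong isentropic solution. They need little regularity inside the gas, but they require the velocity to solve the pressureless equation in the vacuum, which suits boundaries without acceleration. For steady self-gravitating gases, the relative energy naturally contains a non-negative term supported in the vacuum; see {\sc Rein} \cite{Re} and {\sc Carrillo, Charles, Chen, and Yuan} \cite{CCCY}. There the term is supplied by the potential of the steady state.

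\subsubsection{Main motivations}
We know of no weak--strong uniqueness theorem for general time-dependent solutions in a physical vacuum, even smooth and isentropic ones. Nor do we know of a uniqueness theorem for such solutions in the Lipschitz class. There are two obstacles.

First, a weak solution may carry mass outside $\Omega_t$. If the strong solution is extended by zero density, the acceleration of $\Gamma_t$ produces an error which is linear in the difference of the velocities. Second, a weak solution may produce entropy, and near the vacuum this costs almost no energy. We overcome the first obstacle by constructing a vacuum term like that of \cite{Re,CCCY} for an arbitrary Lipschitz flow. We overcome the second by truncating the entropy difference at the level of the enthalpy.

\subsection{Reformulation of the Problems}
We reserve $(\rho,u,S)$ and $p$ for weak solutions. A strong solution $(\bar\rho,v,\bar S)$ with pressure $\bar p$ is described by the variables of \cite{LL} and by the enthalpy $h$:
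\[
q=\frac{\gamma}{\beta}\,\bar p^{\,\beta/\gamma},\qquad \sigma=e^{\bar S/\gamma},\qquad h=\sigma q .
\]
Thus $\bar p^{1/\gamma}=\bar\rho\sigma$ and $\Omega_t=\{q(t)>0\}$. With $D_t=\partial_t+v\cdot\nabla$, the system becomes
\begin{equation}\label{system}
D_tq+\beta q\Div v=0,\qquad D_tv+\sigma\nabla q=0,\qquad D_t\sigma=0\qquad\text{in }\Omega_t .
\end{equation}
The physical vacuum condition reads $0<|\nabla q|<\infty$ on $\Gamma_t$.

\subsection{Dimensional Analysis and Solution Classes}
Lipschitz and H\"older norms on $\Omega_t$ always refer to the Euclidean distance between arbitrary points of $\Omega_t$. The control parameters of \cite{LL} are
\begin{align*}
A'&=\|\nabla q\|_{L^\infty}+\|v\|_{C^{1/2}}+\|\sigma\|_{C^{1/2}}+\|\sigma^{-1}\|_{L^\infty},\\
A_*&=\|q\|_{C^{1+\varepsilon_*}}+\|v\|_{C^{1/2+\varepsilon_*}}+\|\sigma\|_{C^{1/2+\varepsilon_*}}+\|\sigma^{-1}\|_{L^\infty},\\
B&=\|\nabla q\|_{L^\infty}+\|\nabla q\|_{\tC}+\|\nabla v\|_{L^\infty}+\|\nabla\sigma\|_{L^\infty},
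\end{align*}
where $\varepsilon_*>0$ is arbitrarily small and
\[
\|f\|_{\tC}=\sup_{x,x'\in\Omega_t}\frac{|f(x)-f(x')|}{q(x)^{1/2}+q(x')^{1/2}+|x-x'|^{1/2}} .
\]
Their state space $\bbH^{2\varkappa}$ consists of the triples for which $\Omega$ is a bounded $C^{1+}$ domain, $|\nabla q|>0$ on $\Gamma$, $\sigma^{\pm1}$ are bounded, and
\[
\|(q,v,\sigma)\|_\varkappa^2=\sum_{|j|\le2\varkappa}\int_\Omega q^{2\varkappa+\frac1\beta-1}\big(|\partial^jq|^2+q|\partial^jv|^2+q|\partial^j\sigma|^2\big)\,dx<\infty .
\]
For non-integer $\varkappa$ the norm is defined by interpolation. The critical index is $\varkappa_0=\frac12(1+d+\beta^{-1})$.

Near a physical vacuum, a length $\ell$ corresponds to a time $\ell^{1/2}$. Both $\|\nabla v\|_{L^\infty}$ and $\|\nabla q\|_{\tC}$ then have the dimension of an inverse time. We shall see that the second can be dispensed with, and we work in the following classes.

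\begin{defi}[Lipschitz solutions]\label{def lip}
Let $q\ge0$, $q\not\equiv0$, be continuous with compact support in $[0,T]\times\R^d$, and let $v$ and $\sigma>0$ be continuous on $\{q>0\}$. We call $(q,v,\sigma)$ a \emph{Lipschitz solution} if
\begin{equation}\label{lip bounds}
\sup_{0\le t\le T}\big(\Lip q+\Lip\sigma+\|v\|_{L^\infty}+\|\log\sigma\|_{L^\infty}\big)<\infty,\qquad \int_0^T\Lip v(t)\,dt<\infty,
\end{equation}
with norms taken on $\Omega_t$, and \eqref{system} holds in distributions in the interior of $\{q>0\}$.
\end{defi}

Nothing is assumed about $\Gamma_t$, which may even have positive measure. We write
\[
b(t)=1+\sqrt d\,\Lip v(t),\qquad b_\tau(t)=\frac1\tau\int_{[t-\tau,t+\tau]\cap[0,T]}b,\qquad Mb=\sup_{0<\tau\le T}b_\tau .
\]

\begin{defi}[Admissible weak solutions]\label{def weak}
Let $\rho\ge0$, $u$ and $S$ be measurable, with $S\ge S_*$ for some constant $S_*$ and $\rho+\rho|u|^2+p\in L^\infty(0,T;L^1(\R^d))$. Let the data $(\rho_0,u_0,S_0)$ have finite mass and energy, with $S_0\ge S_*$. We call $(\rho,u,S)$ an \emph{admissible weak solution} if:
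\begin{itemize}
\item the first two equations of \eqref{euler} hold in distributions on $[0,T)\times\R^d$ with these data;
\item in the same sense, for every $c\in\R$,
\begin{equation}\label{entropy}
\partial_t\big(\rho(c-S)_+\big)+\Div\big(\rho(c-S)_+u\big)\le0;
\end{equation}
\item for a.e.\ $t$, the total energy $\int(\frac12\rho|u|^2+p/\beta)\,dx$ does not exceed its initial value.
\end{itemize}
\end{defi}

Condition \eqref{entropy} is the usual renormalized entropy inequality \cite{Ta,BF}, imposed only for the functions $\min\{S,c\}$. Finite-mass, energy-admissible weak solutions of the isentropic system are included, with $S$ constant.

\subsection{Main Results}

\begin{theorem}[Weak--Strong Uniqueness]\label{thm uni}
Let $(q,v,\sigma)$ be a Lipschitz solution on $[0,T]$. Then it is an admissible weak solution, and every admissible weak solution with the same initial data satisfies
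\[
\rho=\bar\rho\ \text{ a.e.\ in }(0,T)\times\R^d,\qquad (u,S)=(v,\bar S)\ \text{ a.e.\ in }\{q>0\}.
\]
\end{theorem}

\begin{remark}
Theorem 1.1 of \cite{LL} gives uniqueness among solutions with Lipschitz data, $A'\in L^\infty_t$, $B\in L^1_t$ and $\inf_{\Gamma_t}|\nabla q|>0$. All of these are Lipschitz solutions (Lemma \ref{lem compare}). Theorem \ref{thm uni} drops the bound on $\|\nabla q\|_{\tC}$ and the non-degeneracy for one solution, and it asks for no regularity of the other. For constant entropy it improves the uniqueness theorem of \cite{IT} in the same way. A quantitative version is Theorem \ref{thm stab}.
\end{remark}

The main ingredient is the following regularity property.

\begin{theorem}[Regularity of the Vacuum Boundary]\label{thm bdry}
Let $(q,v,\sigma)$ be a Lipschitz solution. For every $t$ and $x\in\Gamma_t$ there is a vector $a(t,x)$ such that
\[
h(t,x+\xi)=\big(a(t,x)\cdot\xi\big)_++o(|\xi|)\qquad\text{as }\xi\to0 .
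\]
Boundary particles have acceleration $-a$, and $|\frac{d}{dt}a|\le Cb|a|$ along their paths. Moreover,
\begin{equation}\label{a holder}
|a(t,x)-a(t,x')|\le C\,Mb(t)\,|x-x'|^{1/2}\qquad\text{for }x,x'\in\Gamma_t .
\end{equation}
For a.e.\ $t$, the set $\Gamma_t$ is a $C^{1,1/2}$ hypersurface near each point where $a\ne0$.
\end{theorem}

\begin{remark}
A boundary particle is therefore accelerated either at all times or at none. While a solution stays Lipschitz, the physical vacuum condition is neither created nor lost.
\end{remark}

\begin{theorem}[Unconditional Well-posedness]\label{thm wp}
Let $\varkappa>\varkappa_0+\frac12$. For data in $\bbH^{2\varkappa}$, the solution in $C([0,T];\bbH^{2\varkappa})$ given by \cite[Theorem 1.3]{LL} is the only admissible weak solution on $[0,T]$. An admissible weak solution with any other data satisfies $\scD(t)\le C\scD(0)$ for a.e.\ $t$, where $\scD$ is the $L^2$-type distance \eqref{def D} to this solution.
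\end{theorem}

\begin{remark}
The difference estimate of \cite[Theorem 3.1]{LL} requires two regular solutions whose functions $q$ are close in the Lipschitz norm. Here the second solution may contain shocks and may have any support. We do not lower the threshold $\varkappa_0+\frac12$ for existence.
\end{remark}

\begin{theorem}[Continuation Criterion]\label{thm cont}
Let $\varkappa>\varkappa_0+\frac12$ and $T_*<\infty$. A solution in $C([0,T_*);\bbH^{2\varkappa})$ can be continued beyond $T_*$ provided that, for some $\varepsilon_0>0$,
\begin{equation}\label{criterion}
\sup_{t<T_*}\|q(t)\|_{C^{1+\varepsilon_0}(\Omega_t)}<\infty\qquad\text{and}\qquad\int_0^{T_*}\|\nabla v(t)\|_{L^\infty(\Omega_t)}\,dt<\infty .
\end{equation}
\end{theorem}

\begin{remark}
The criterion of \cite{LL} requires $A_*\in L^\infty_t$, $B\in L^1_t$ and uniform non-degeneracy. We keep one term of $A_*$ and one term of $B$. The essential gain is the removal of $\|\nabla q\|_{\tC}$, which is also present in the criterion of \cite{IT}.
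\end{remark}

\subsection{Outline of the Arguments}
In \S\ref{sec bdry} we average $q$ in time along particle paths. The gradient of the average is close to a difference quotient of $v$, which is Lipschitz in space. This yields Theorem \ref{thm bdry}. In \S\ref{sec ext} we continue $v$ and $h$ into the vacuum by a Whitney construction, so that the equations hold there up to errors controlled by the negative part of the continued enthalpy.

In \S\ref{sec uni} these extensions are used as test functions in a relative energy. The resulting Gr\"onwall weight is the maximal function $Mb$, which need not be integrable. Its truncations have integrals of sub-logarithmic growth, and this suffices. We borrow this last device from the theory of flows of rough vector fields \cite{Ja,BC}.

In \S\ref{sec cont} the time averages give a logarithmic bound for $\|\nabla q\|_{\tC}$, which is used as in Beale, Kato, and Majda \cite{BKM}. The results of \cite{LL} are used only in \S\ref{sec cont}. In particular, Theorems \ref{thm uni} and \ref{thm bdry} do not depend on them.

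\section{Lipschitz Solutions and Their Vacuum Boundaries}\label{sec bdry}
Fix a Lipschitz solution. Implicit constants depend on $d$, $\beta$, $T$, the size of the support, and the bounds \eqref{lip bounds}. They stay bounded when $T$ ranges over a compact subset of $(0,\infty)$. From Lemma \ref{lem osc} to the end of \S\ref{sec uni}, they may also depend on the modulus of integrability of $b$. For a non-trivial closed interval $J\subset[0,T]$ we put
\[
\omega_J=\int_Jb,\qquad\text{so that}\qquad |J|\le\omega_J\lesssim1 .
\]

\subsection{Particle Paths}\label{sec paths}
Extend each component of $v$ by McShane's formula and truncate it. This gives a bounded measurable field on $[0,T]\times\R^d$, still called $v$, with $\Lip v(t)\le b(t)$. Let $X_t$ be its flow. The map $(t,y)\mapsto(t,X_t(y))$ is bi-Lipschitz, and it turns $D_t$ into $\partial_t$.

On $\{q>0\}$ we have $|D_t\log q|\lesssim b$. Since $q$ is continuous, no path enters or leaves this set. Hence $\Omega_t=X_t(\Omega_0)$ and $\Gamma_t=X_t(\Gamma_0)$. For fixed $t$, write $Y_s=X_s\circ X_t^{-1}$. If $s,t\in J$, then
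\begin{equation}\label{flow}
\begin{gathered}
|Y_s(x)-Y_s(x')-(x-x')|\lesssim\omega_J|x-x'|,\\
|q(s,Y_s(x))-q(t,x)|\lesssim\omega_J\,q(t,x).
\end{gathered}
\end{equation}

We extend $\sigma(0)$ to a Lipschitz function on $\R^d$ with the same upper and lower bounds, and transport it by the flow. Then $D_t\sigma=0$ and $D_th=-\beta h\Div v$ hold a.e.\ in $(0,T)\times\R^d$.

By \eqref{system}, the function $v(t,X_t(y))$ is Lipschitz in $t$, uniformly for $y\in\Omega_0$. It is Lipschitz in $y$ for a.e.\ $t$, so it extends continuously to $[0,T]\times\overline{\Omega}_0$. After changing $v$ on a null set of times, we may assume that $v(t,X_t(y))$ equals this extension.

Finally, let $\cW$ be the class of bounded continuous functions $f$ on $[0,T]\times\R^d$ with $\partial_tf,\nabla f\in L^1_tL^\infty_x$. It is invariant under composition with the flow and its inverse. It contains $q$, $h$, $\bar p$ and $\log\sigma$.

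\subsection{Time Averages}
Let $\chi_J$ be the symmetric tent function supported on $J$ with integral one. Then $|\chi_J'|\lesssim|J|^{-2}$. For $t\in J$, define
\[
q_J(x)=\int\chi_J(s)\,q(s,Y_s(x))\,ds\quad\text{on }\R^d,
\]
\[
G_J(x)=-\frac1{\sigma(t,x)}\int\chi_J(s)\,\partial_s\big[v(s,Y_s(x))\big]\,ds\quad\text{on }\overline\Omega_t .
\]

\begin{lemma}\label{lem avg}
The function $q_J$ is Lipschitz, $\{q_J>0\}=\Omega_t$, and
\[
|q_J-q(t)|\lesssim\omega_J\,q(t),\qquad |\nabla q_J-G_J|\lesssim\omega_J\ \text{ a.e.\ in }\Omega_t,\qquad \Lip G_J\lesssim\omega_J|J|^{-2}.
\]
\end{lemma}

\begin{proof}
The statements on $q_J$ and the first bound follow from \eqref{flow}. Since $\nabla Y_s=I+O(\omega_J)$ and $\nabla q$ is bounded,
\[
\nabla q_J=\int\chi_J(s)\,(\nabla q)(s,Y_s)\,ds+O(\omega_J).
\]
In $\Omega_t$ the integral equals $G_J$, by the last two equations of \eqref{system}.

Integration by parts gives $\sigma G_J=\int\chi_J'(s)\,v(s,Y_s)\,ds$, whose Lipschitz constant is $O(\omega_J|J|^{-2})$. The last bound follows because $G_J$ is bounded, $\sigma^{-1}$ is Lipschitz, and $\omega_J|J|^{-2}\ge T^{-1}$.
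\end{proof}

The next lemma lets us integrate a gradient bound without knowing the shape of $\Omega_t$.

\begin{lemma}\label{lem cone}
Let $f\ge0$ be Lipschitz on an open ball, and suppose that $|\nabla f-g|\le\eta$ a.e.\ in $\{f>0\}$ for a constant vector $g$. If $x$, $x'$ lie in the ball and $x\in\overline{\{f>0\}}$, then
\[
f(x')\ge f(x)+g\cdot(x'-x)-\eta|x'-x| .
\]
\end{lemma}

\begin{proof}
By continuity we may assume $f(x)>0$. The function $y\mapsto f(y)-g\cdot y$ is locally $\eta$-Lipschitz in $\{f>0\}$. So the inequality holds along the segment from $x$ to $x'$ up to the first zero of $f$. If there is such a zero, the right side is non-positive there. It is affine along the segment and positive at $x$, so it is non-positive at $x'$ as well.
\end{proof}

\subsection{The Boundary Acceleration}

\begin{prop}\label{prop a}
For each $t$ and $x_0\in\Gamma_t$ there is a vector $N=N(t,x_0)$ such that, whenever $t\in J$ and $|\xi|<|J|^2$,
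\begin{gather}
|N-G_J(x_0)|\lesssim\omega_J,\label{N G}\\
|q(t,x_0+\xi)-(N\cdot\xi)_+|\lesssim\omega_J|\xi|,\label{expansion}\\
N\cdot\xi\ge-C\omega_J|\xi|\quad\text{if }x_0+\xi\in\overline\Omega_t .\label{one side}
\end{gather}
The vector $a=\sigma N$ is bounded. Along each boundary path it is absolutely continuous, and for a.e.\ $t$,
\begin{equation}\label{a ode}
\frac{d}{dt}v=-a,\qquad \Big|\frac{d}{dt}a\Big|\lesssim b|a| .
\end{equation}
\end{prop}

\begin{proof}
Put $g=G_J(x_0)$. By Lemma \ref{lem avg}, $|\nabla q_J-g|\le C\omega_J$ a.e.\ in $\Omega_t\cap B(x_0,|J|^2)$. Apply Lemma \ref{lem cone} with base point $x_0$, and then with base point $x_0+\xi$. This gives
\begin{align*}
q_J(x_0+\xi)&\ge g\cdot\xi-C\omega_J|\xi|,\\
q_J(x_0+\xi)&\le g\cdot\xi+C\omega_J|\xi|\qquad\text{if }x_0+\xi\in\overline\Omega_t .
\end{align*}
We also know that $q_J\ge0$, that $q_J=0$ outside $\Omega_t$, and that $|q_J-q(t)|\lesssim\omega_J|\xi|$ at $x_0+\xi$. Hence \eqref{expansion} and \eqref{one side} hold with $g$ in place of $N$.

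Compare these expansions for two intervals $J,J'\ni t$. Since $g\cdot\xi=(g\cdot\xi)_+-(-g\cdot\xi)_+$, we obtain
\[
|G_J(x_0)-G_{J'}(x_0)|\lesssim\omega_J+\omega_{J'} .
\]
So $G_J(x_0)$ has a limit $N$ as $|J|\to0$, and \eqref{N G}--\eqref{one side} follow. By \eqref{expansion}, $|N|\le\Lip q$. The first relation in \eqref{a ode} follows from the definition of $G_J$ and Lebesgue's differentiation theorem.

For the second relation, let $N_s=N(s,Y_s(x_0))$, and let $J$ be the interval between $s$ and $t$. Take $x=x_0+\xi$ and $x'=x_0$ in \eqref{flow}, use \eqref{expansion} at both times, and let $\xi\to0$ along rays. We find
\[
|(N_s\cdot\xi)_+-(N_t\cdot\xi)_+|\lesssim\omega_J(|N_s|+|N_t|)|\xi|\qquad\text{for all }\xi .
\]
Hence $|N_s-N_t|\lesssim\omega_J(|N_s|+|N_t|)$. Since $\sigma$ is constant along paths, the proof is complete.
\end{proof}

From now on we omit $t$ when it is fixed.

\begin{lemma}\label{lem geom}
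For every $t$, the following hold.
\begin{enumerate}
\item[(i)] If $x_0,x_1\in\Gamma_t$ and $g\in\R^d$, then
\[
|g\cdot(x_1-x_0)|\le|x_1-x_0|\sup_{\Gamma_t\cap[x_0,x_1]}|a-g| .
\]
\item[(ii)] If $x\notin\overline\Omega_t$ and $x_0$ is a nearest point to $x$ in $\overline\Omega_t$, then $a(x_0)\cdot(x-x_0)=-|a(x_0)|\,|x-x_0|$.
\item[(iii)] $a=0$ Lebesgue-a.e.\ on $\Gamma_t$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $e=x_1-x_0$. We claim that $a\cdot e\le0$ somewhere on $\Gamma_t\cap[x_0,x_1]$. Suppose that $a(x_0)\cdot e>0$. By \eqref{expansion}, $x_0+se\in\Omega_t$ for small $s>0$. Let $x'\in\Gamma_t$ be the first point at which the segment then leaves $\Omega_t$. Since $x'-se\in\Omega_t$ for small $s>0$, \eqref{one side} gives $a(x')\cdot e\le0$. This proves the claim. By symmetry, $a\cdot e\ge0$ somewhere on the same set, and (i) follows.

(ii) If $\xi\cdot(x-x_0)>0$, then $q(x_0+s\xi)=0$ for small $s>0$. So $a(x_0)\cdot\xi\le0$ for all such $\xi$, and $a(x_0)$ is a non-positive multiple of $x-x_0$.

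(iii) The function $q(t)$ is differentiable a.e., and $\xi\mapsto(N\cdot\xi)_+$ is linear only if $N=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm bdry}]
The expansion and the statements along paths are contained in Proposition \ref{prop a}. Let $x,x'\in\Gamma_t$ with $0<|x-x'|\le T^2$, and choose $J\ni t$ with $|J|^2=|x-x'|$. By \eqref{N G} and Lemma \ref{lem avg},
\begin{equation}\label{N diff}
|N(x)-N(x')|\lesssim\omega_J\le|x-x'|^{1/2}Mb(t).
\end{equation}
Since $\sigma$ is Lipschitz, $a$ is bounded and $Mb\ge1$, this proves \eqref{a holder}.

Now suppose that $Mb(t)<\infty$, which is true for a.e.\ $t$. Let $a(x_0)\ne0$ and $e=a(x_0)/|a(x_0)|$. For small $r$ and $\xi\perp e$ with $|\xi|\le r$, the segment joining the points $x_0+\xi\pm re$ meets $\Gamma_t$, by \eqref{expansion} and \eqref{one side}. By Lemma \ref{lem geom}(i) and \eqref{a holder},
\[
|a(x)\cdot(x'-x)|\lesssim Mb(t)\,|x'-x|^{3/2}\qquad\text{on }\Gamma_t .
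\]
Thus $\Gamma_t$ is, near $x_0$, a differentiable graph over $e^\perp$ with normal $a/|a|\in C^{1/2}$.
\end{proof}

Where the boundary degenerates, we need a version of \eqref{a holder} that improves as $a$ becomes small. It is an interpolation inequality of Landau--Kolmogorov type.

\begin{lemma}\label{lem osc}
There is $\tau_0\in(0,T]$ such that, for $0<\tau\le\tau_0$, $x,x'\in\Gamma_t$ and $r=|x-x'|$,
\begin{align}
|a(x)-a(x')|&\lesssim\big(|a(x)|+r\tau^{-2}\big)\,\tau b_\tau(t),\label{osc a}\\
|v(x)-v(x')|&\lesssim\tau|a(x)|+r\tau^{-1}.\label{osc v}
\end{align}
In particular, for each $\eta>0$ there is $C_\eta$, independent of $t$, with
\begin{equation}\label{osc eta}
|a(x)-a(x')|\le\eta|a(x)|+C_\eta r .
\end{equation}
\end{lemma}

\begin{proof}
Choose $J\ni t$ of length $\tau$, and put $W(s)=v(s,Y_s(x))-v(s,Y_s(x'))$. Then $|W(s)|\lesssim b(s)r$, so
\[
\Big|\int\chi_JW'\,ds\Big|=\Big|\int\chi_J'W\,ds\Big|\lesssim r\tau^{-2}\omega_J .
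\]
By \eqref{a ode}, $W'(t)=a(x')-a(x)$, and the oscillation of $W'$ on $J$ is at most $C(|a(x)|+|a(x')|)\omega_J$. Therefore
\[
|a(x)-a(x')|\le C\big(|a(x)|+|a(x')|+r\tau^{-2}\big)\omega_J .
\]
Choose $\tau_0$ so that $C\omega_J\le\frac12$ whenever $|J|\le\tau_0$. Then $|a(x')|\le|a(x)|+|a(x)-a(x')|$ can be absorbed, and \eqref{osc a} follows from $\omega_J\le\tau b_\tau(t)$.

It also follows that $\sup_J|W'|\lesssim|a(x)|+r\tau^{-2}$. Since $|W(t)|\le\tau^{-1}\int_J|W|+\tau\sup_J|W'|$, we get \eqref{osc v}. Finally, $\tau b_\tau(t)\to0$ uniformly in $t$ as $\tau\to0$, which gives \eqref{osc eta}.
\end{proof}

\begin{lemma}\label{lem layer}
For $0<\epsilon\le1$, the $\epsilon$-neighborhood of $\{x\in\Gamma_t:|a(x)|\ge\epsilon^{1/2}\}$ has measure $O(\epsilon^{1/2})$, uniformly in $t$.
\end{lemma}

\begin{proof}
Let $x_0$ belong to this set. By \eqref{osc eta}, we have $|a-a(x_0)|\le\frac12|a(x_0)|$ on $\Gamma_t\cap B(x_0,c\epsilon^{1/2})$, for a fixed $c>0$. By Lemma \ref{lem geom}(i), this piece of $\Gamma_t$ lies on a $1$-Lipschitz graph over $a(x_0)^\perp$; it is a single point if $d=1$. Its $\epsilon$-neighborhood thus has measure $O(\epsilon^{1+(d-1)/2})$. The set is covered by $O(\epsilon^{-d/2})$ such balls.
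\end{proof}

\subsection{Comparison with the Classical Solution Class}

\begin{lemma}\label{lem compare}
\begin{enumerate}
\item[(i)] Let $q\in C^1(\overline\Omega)$ be positive in the bounded open set $\Omega$, with $q=0$ and $\nabla q\ne0$ on $\Gamma=\partial\Omega$. Let $r>0$, and suppose that $|\nabla q-\nabla q(x_0)|\le\frac14|\nabla q(x_0)|$ in $\Omega\cap B(x_0,2r)$ for every $x_0\in\Gamma$. Then any $x,x'\in\Omega$ with $|x-x'|=r$ are joined in $\Omega$ by a path of length at most $3r$.
\item[(ii)] A classical solution with Lipschitz data, $A'\in L^\infty_t$, $B\in L^1_t$ and $|\nabla q|\ge c_0>0$ on $\Gamma_t$ is a Lipschitz solution, and $b\lesssim1+B$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $[x,x']\subset\Omega$, there is nothing to prove. Otherwise take $x_0\in\Gamma\cap[x,x']$, and put $e=\nabla q(x_0)/|\nabla q(x_0)|$ and $x''=\frac12(x+x')+re$. Then $e\cdot(x''-x)\ge r/2$ and $|x''-x|\le3r/2$. Lemma \ref{lem cone}, applied to the zero extension of $q$ on $B(x_0,2r)$, gives $q>0$ on $[x,x'']$. The same holds on $[x',x'']$.

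(ii) In $\Omega_t\cap B(x_0,2r)$ we have $|\nabla q-\nabla q(x_0)|\lesssim Br^{1/2}$. If $Br^{1/2}\le c$ for a suitable constant $c>0$, then (i) gives $|v(x)-v(x')|\le3Br$ for $|x-x'|=r$. Otherwise $|v(x)-v(x')|\le A'r^{1/2}\le A'Br/c$. So $\Lip v\lesssim B$. The flow is therefore bi-Lipschitz, and it transports the Lipschitz bound of $\sigma(0)$.
\end{proof}

\section{Extension into the Vacuum}\label{sec ext}
Let $\delta(t,x)=\dist(x,\Omega_t)$, and let $\pi=\pi(t,x)$ be a point of $\overline\Omega_t$ nearest to $x$. This point is unique for a.e.\ $x$. Where $\delta>0$, define
\begin{equation}\label{def m}
\begin{gathered}
\theta=|a(\pi)|+\delta,\qquad m=\min\{1,\theta\delta\},\\
\osc=\sup\big\{|a(x')-a(\pi)|:x'\in\Gamma_t,\ |x'-\pi|\le K\delta\big\},
\end{gathered}
\end{equation}
where $K$ is a constant fixed in the proof below. On $\overline\Omega_t$ we put $m=0$. Thus $m\simeq\delta$ near a physical vacuum, and $m\simeq\delta^2$ near a boundary without acceleration.

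In a bounded region we have $\theta\lesssim1$ and $m\simeq\theta\delta$. There Lemma \ref{lem osc}, with $r\le K\delta$, gives
\begin{equation}\label{osc bound}
\osc\lesssim\min\big\{\theta,\ m^{1/2}b_\tau(t)\big\},\qquad\text{where }\tau=\tau_0(\delta/\theta)^{1/2}.
\end{equation}

\begin{prop}\label{prop ext}
There are a vector field $V\in\cW$ and a function $H\in\cW$, equal to $v$ and $h$ on $\overline\Omega_t$, with $|\nabla V|\lesssim b$ and the following properties. For every $t$,
\begin{equation}\label{ext size}
-H\simeq m,\qquad |V-v\circ\pi|\lesssim m^{1/2}\qquad\text{on }\{q=0\}.
\end{equation}
With $\tD=\partial_t+V\cdot\nabla$, we have a.e.\ in $\{q=0\}$
\begin{equation}\label{ext eq}
|V-v|\lesssim bm^{1/2},\qquad|\tD H|\lesssim bm,\qquad|\tD V+\nabla H|\lesssim bm^{1/2}+\osc\,\mathbf 1_{\{0<\delta<1\}} .
\end{equation}
\end{prop}

\begin{proof}
\textbf{Step 1: The construction.}
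Let $\delta_0=\dist(\cdot,\Omega_0)$, and let $\{\varphi_k\}$ be a Whitney partition of unity of $\R^d\setminus\overline\Omega_0$ \cite[Chapter VI]{St}. The $\varphi_k$ are non-negative, and their supports have bounded overlap. There are points $y_k\in\Gamma_0$ such that $|y-y_k|\lesssim\delta_0(y)$ and $|\nabla\varphi_k(y)|\lesssim\delta_0(y)^{-1}$ on the support of $\varphi_k$. Put
\begin{gather*}
\phi_k=\varphi_k\circ X_t^{-1},\qquad\varrho=\delta_0\circ X_t^{-1},\qquad x_k=X_t(y_k),\\
v_k=v(t,x_k),\qquad a_k=a(t,x_k),\qquad \ell_k=a_k\cdot(x-x_k).
\end{gather*}
Then $D_t\phi_k=D_t\varrho=0$, $\varrho\simeq\delta$ and $|\nabla\varrho|\lesssim1$. On the support of $\phi_k$ we have $|\nabla\phi_k|\lesssim\delta^{-1}$, $|x-x_k|\lesssim\delta$ and $|x_k-\pi|\le K\delta$; this fixes $K$. Outside $\overline\Omega_t$, define
\[
V=\sum_k\phi_kv_k,\qquad H=\sum_k\phi_k\ell_k-\Lambda\varrho^2,
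\]
where $\Lambda$ is a large constant. Choose $R$ with $\overline\Omega_t\subset B(0,R)$ for all $t$. In Steps 2 and 3 we assume $|x|<R+2$ and $\delta>0$.

\medskip\noindent\textbf{Step 2: Size.}
Let $x$ lie in the support of $\phi_k$. By Lemma \ref{lem geom}(ii),
\[
\ell_k+|a(\pi)|\delta=(a_k-a(\pi))\cdot(x-x_k)+a(\pi)\cdot(\pi-x_k).
\]
We estimate the last term by Lemma \ref{lem geom}(i). We also use \eqref{osc v}, with $\tau$ as in \eqref{osc bound}. This gives
\begin{equation}\label{pieces}
\begin{gathered}
\big|\ell_k+|a(\pi)|\delta\big|\lesssim\osc\,\delta,\qquad |a_k|\lesssim\theta,\\
|v_k-v(\pi)|\lesssim m^{1/2},\qquad|v_k-v(x)|\lesssim b\delta .
\end{gathered}
\end{equation}
By \eqref{osc eta} with $\eta$ small,
\[
\Big|\sum_k\phi_k\ell_k+|a(\pi)|\delta\Big|\le\tfrac12|a(\pi)|\delta+C\delta^2 .
\]
Hence $-H\simeq\theta\delta$ once $\Lambda$ is large. This proves \eqref{ext size}. We also obtain $|V-v|\lesssim b\delta\lesssim bm^{1/2}$.

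\medskip\noindent\textbf{Step 3: Derivatives.}
Since $\sum\nabla\phi_k=0$, we may subtract a quantity independent of $k$ in any sum that contains $\nabla\phi_k$. So \eqref{pieces} yields
\[
|\nabla V|\lesssim\min\{b,\ m^{1/2}\delta^{-1}\},\qquad \nabla H=\sum_k\phi_ka_k+O(\osc+\delta),\qquad|\nabla H|\lesssim\theta .
\]
By \eqref{a ode},
\[
D_tV=-\sum_k\phi_ka_k,\qquad D_tH=\sum_k\phi_k\big[\dot a_k\cdot(x-x_k)+a_k\cdot(v-v_k)\big]=O(b\theta\delta).
\]
Now write $\tD=D_t+(V-v)\cdot\nabla$ and use $|V-v|\lesssim b\delta$. The sums $\sum\phi_ka_k$ cancel, and we find
\[
|\tD V+\nabla H|\lesssim bm^{1/2}+\osc+\delta,\qquad|\tD H|\lesssim b\theta\delta .
\]
This is \eqref{ext eq}, because $\delta\lesssim m^{1/2}$, and because $\osc\lesssim1=m$ when $\delta\ge1$.

\medskip\noindent\textbf{Step 4: Gluing.}
Take a smooth cutoff $0\le\zeta\le1$ equal to $1$ on $B(0,R+1)$ and supported in $B(0,R+2)$. Replace $(V,H)$ by $(\zeta V,\ \zeta H-1+\zeta)$. Where $\zeta\ne1$ we have $m=1$, so all the bounds persist.

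By \eqref{ext size}, $V$ and $H$ are continuous across $\Gamma_t$. Thus $\Lip V(t)\lesssim b(t)$ and $\Lip H(t)\lesssim1$ on $\R^d$. Along every particle path both functions are absolutely continuous, with derivatives $O(b)$. Hence $V,H\in\cW$.

It remains to check \eqref{ext eq} on $\Gamma_t$, in case this set has positive measure. There $V=v$ and $H=0$, so $\tD H=0$ and $\nabla H=0$ a.e. Also $\tD V=-a=0$ a.e., by Lemma \ref{lem geom}(iii).
\end{proof}

\section{Uniqueness among Weak Solutions}\label{sec uni}
Let $(\rho,u,S)$ be an admissible weak solution with arbitrary data. Constants may now also depend on $S_*$, but on no other feature of the weak solution.

\subsection{Difference Functionals}
Put
\[
\lambda=\log\sigma,\qquad z=S/\gamma-\lambda,\qquad\mu=\min\{z,h\},\qquad \Pi=\frac p\beta+\bar p-\rho h(1+\mu).
\]
The function $\mu$ is bounded. Since $p^{1/\gamma}q=\rho he^z$, we have
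\begin{equation}\label{Pi}
\Pi=\frac1\beta\Big(p-\gamma p^{1/\gamma}\bar p^{\,\beta/\gamma}+\beta\bar p\Big)+\rho h\big(e^z-1-\mu\big).
\end{equation}
The first term is non-negative by Young's inequality, and it vanishes only if $p=\bar p$. The second is non-negative because $\mu\le z$. In the vacuum $\{q=0\}$, we simply have $\Pi=p/\beta$.

With $\mu_\pi=\min\{S/\gamma-\lambda\circ\pi,\ h\}$ and $m$ as in \eqref{def m}, define
\begin{equation}\label{def D}
\scD(t)=\int_{\R^d}\Pi+\rho\big(|u-v\circ\pi|^2+\mu_\pi^2+m\big)\,dx .
\end{equation}
This functional does not depend on any extension of the strong solution. At $t=0$ it is computed from the data.

Suppose that $\scD(t)=0$. Then $p=\bar p$, so $\rho>0$ a.e.\ in $\Omega_t$ and $\rho=0$ a.e.\ outside. In $\Omega_t$ we get $u=v$ and $\mu=0$, and hence $z=0$ because $h>0$. So $\scD(t)=0$ exactly when the two states coincide.

\begin{theorem}\label{thm stab}
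For every $\eta\in(0,1)$ and a.e.\ $t\in(0,T)$,
\begin{equation}\label{stab}
\scD(t)\le C_\eta\big(\scD(0)+\scD(0)^{1-\eta}\big).
\end{equation}
The linear bound $\scD(t)\le C\scD(0)$ holds if $Mb\in L^1(0,T)$, for instance if $b\log b$ is integrable. It also holds for the solutions in Lemma \ref{lem compare}(ii).
\end{theorem}

For the proof we use the extensions of Proposition \ref{prop ext}. Put $w=u-V$ and $H_-=\max\{-H,0\}$, and define
\[
E(t)=\int_{\R^d}\Pi+\rho\big(\tfrac12|w|^2+\tfrac12\mu^2+H_-\big)\,dx .
\]
We have $|\mu-\mu_\pi|\le|\lambda-\lambda\circ\pi|\lesssim\min\{1,\delta\}\le m^{1/2}$. Together with \eqref{ext size}, this shows
\begin{equation}\label{equiv}
E\simeq\scD .
\end{equation}

\subsection{Energy Estimates}
\begin{proof}[Proof of Theorem \ref{thm stab}]
\textbf{Step 1: Test functions.}
All densities and fluxes in Definition \ref{def weak} belong to $L^\infty_tL^1_x$. We may therefore test the equations with $f\in\cW$ times a cutoff in time, where $f\ge0$ in the case of \eqref{entropy}. To see this, cut $f$ off at infinity, mollify in $x$, mollify in $t$, and remove the three approximations in the reverse order.

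Let $k\in\cW$, and let $\Theta$ be smooth and non-decreasing, with $\Theta=0$ on $(-\infty,0]$. Test the inequality for $\rho(c-S/\gamma)_+$ with $\Theta(k-c)$, and integrate in $c$. Only a bounded range of $c$ contributes, and
\[
\int(c-S/\gamma)_+\,\Theta(k-c)\,dc=F(k-S/\gamma),\qquad F(s)=\int_0^\infty c\,\Theta(s-c)\,dc .
\]
As $\Theta$ increases to $\mathbf 1_{(0,\infty)}$, we have $F\to\frac12s_+^2$ and $F'\to s_+$ locally uniformly. Now let the time cutoff tend to $\mathbf 1_{[0,t]}$. For a.e.\ $t$ we obtain
\begin{equation}\label{entropy k}
\Big[\int\tfrac12\rho\,(k-S/\gamma)_+^2\,dx\Big]_0^t\le\int_0^t\!\!\int\rho\,(k-S/\gamma)_+\big(\partial_tk+u\cdot\nabla k\big)\,dx\,ds .
\end{equation}

\medskip\noindent\textbf{Step 2: The relative energy inequality.}
We have $(h-z)_+=h-\mu$ and $H=h-H_-$. So the integrand of $E$ equals
\[
\Big(\tfrac12\rho|u|^2+\frac p\beta\Big)-\rho u\cdot V+\rho\big(\tfrac12|V|^2-H-\tfrac12h^2\big)+\tfrac12\rho\,(h+\lambda-S/\gamma)_+^2+\bar p .
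\]
We treat these five terms in turn by the energy inequality, the momentum equation, the mass equation, \eqref{entropy k} with $k=h+\lambda$, and the identity
\[
\partial_t\bar p+\Div(\bar pV)=-\beta\bar p\Div V .
\]
Since $\partial_t+u\cdot\nabla=\tD+w\cdot\nabla$, we get $E(t)-E(0)\le-\int_0^t\!\int I\,dx\,ds$ for a.e.\ $t$, where
\begin{align*}
I={}&\rho\,w\cdot(w\cdot\nabla)V+\rho\mu\,w\cdot\nabla(h+\lambda)+\rho\,w\cdot\big(\tD V+\nabla H-h\nabla\lambda\big)\\
&+(p+\beta\bar p)\Div V+\rho\,\tD H+\rho\mu\,\tD h-\rho(h-\mu)\tD\lambda .
\end{align*}

In $\{q>0\}$, the system \eqref{system} gives
\[
\tD V+\nabla H-h\nabla\lambda=D_tv+\sigma\nabla q=0,\qquad\tD\lambda=0,\qquad\tD H=\tD h=-\beta h\Div V .
\]
The second line of $I$ thus equals $\beta\Pi\Div V$ there. In $\{q=0\}$, the functions $h$, $\bar p$ and $\tD h$ vanish a.e., and $p=\beta\Pi$. Altogether,
\begin{align*}
I={}&\rho\,w\cdot(w\cdot\nabla)V+\rho\mu\,w\cdot\nabla(h+\lambda)+\beta\Pi\Div V\\
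&+\mathbf 1_{\{q=0\}}\,\rho\,\big[w\cdot(\tD V+\nabla H)+\tD H+\mu\tD\lambda\big].
\end{align*}

The first line is bounded by $Cb$ times the integrand of $E$. For the second line we use \eqref{ext eq}, the relation $H_-\simeq m$, and $|\tD\lambda|=|(V-v)\cdot\nabla\lambda|\lesssim bm^{1/2}$. We conclude that
\begin{equation}\label{rel energy}
E(t)\le E(0)+C\int_0^t\Big(bE+\int_{\{0<\delta<1\}}\rho|w|\,\osc\,dx\Big)ds .
\end{equation}

\medskip\noindent\textbf{Step 3: The linear bounds.}
By \eqref{osc bound}, $\osc\lesssim m^{1/2}Mb$, so the inner integral in \eqref{rel energy} is $O(Mb\,E)$. If $Mb\in L^1$, Gr\"onwall's inequality gives $E(t)\lesssim E(0)$. The maximal function is integrable whenever $b\log b$ is \cite[Chapter I]{St}.

For the solutions in Lemma \ref{lem compare}(ii), we have $a=\sigma\nabla q$ on $\Gamma_t$ and $|a|\gtrsim1$. Hence $m\simeq\delta$ and $\osc\lesssim(1+B)\delta^{1/2}$ for $0<\delta<1$. Gr\"onwall's inequality applies again.

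\medskip\noindent\textbf{Step 4: Removing a boundary layer.}
In the general case, let $0<\epsilon\le1$. Where $\epsilon<\delta<1$, the time scale in \eqref{osc bound} is at least $c\epsilon^{1/2}$. So
\[
\int_{\{\epsilon<\delta<1\}}\rho|w|\,\osc\,dx\lesssim (M_\epsilon b)\,E,\qquad M_\epsilon b=\sup_{c\epsilon^{1/2}\le\tau\le T}b_\tau .
\]
Where $0<\delta\le\epsilon$, we use $\osc\lesssim\theta\lesssim1$. Since $S\ge S_*$, we also have $\rho\lesssim1+p=1+\beta\Pi$ there. Thus
\[
\int_{\{0<\delta\le\epsilon\}}\rho|w|\,\osc\,dx\lesssim E+\int_{\{0<\delta\le\epsilon\}}\theta^2\,dx\lesssim E+\epsilon^{1/2}.
\]
Indeed, $\theta^2\lesssim\epsilon$ where $|a(\pi)|<\epsilon^{1/2}$, and the rest of the layer has measure $O(\epsilon^{1/2})$ by Lemma \ref{lem layer}. Gr\"onwall's inequality now gives
\begin{equation}\label{gronwall}
E(t)\le C\big(E(0)+\epsilon^{1/2}\big)\exp\Big(C\int_0^TM_\epsilon b\Big).
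\end{equation}

\medskip\noindent\textbf{Step 5: The truncated maximal function.}
For $L>0$, split $b=b\mathbf 1_{\{b\le L\}}+b\mathbf 1_{\{b>L\}}$. The averages of the first part are at most $2L$. For the second part, bound the supremum over $\tau$ by twice the sum over dyadic values of $\tau$. There are $O(1+|\log\epsilon|)$ of these, and each average has integral at most $2\int_{\{b>L\}}b$. Hence
\[
\int_0^TM_\epsilon b\le2LT+C\big(1+|\log\epsilon|\big)\int_{\{b>L\}}b .
\]
Choosing $L$ large in terms of $\eta$, we turn \eqref{gronwall} into
\[
E(t)\le C_\eta\,\epsilon^{-\eta/2}\big(E(0)+\epsilon^{1/2}\big).
\]
If $E(0)=0$, let $\epsilon\to0$. Otherwise take $\epsilon=\min\{1,E(0)^2\}$. In view of \eqref{equiv}, this proves \eqref{stab}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm uni}]
Equal data give $\scD(0)=0$. By \eqref{stab}, $\scD(t)=0$ for a.e.\ $t$, so the two solutions coincide.

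It remains to check that a Lipschitz solution is admissible. By \eqref{system} and Liouville's formula, $\bar\rho(t,X_t)\det\nabla X_t$ does not depend on $t$. Hence
\[
\frac{d}{dt}\int\bar\rho f\,dx=\int\bar\rho\,D_tf\,dx\qquad\text{for }f\in\cW .
\]
In $\Omega_t$ we have $\bar\rho D_tV=-\nabla\bar p$ and $D_t\bar S=0$, and $\bar p(t)$ is Lipschitz on $\R^d$. For a test function $\psi$, the choices $f=\psi$, $f=V\cdot\psi$ and $f=(c-\bar S)_+\psi$ give the mass equation, the momentum equation, and \eqref{entropy} with equality. The choice $f=\frac12|V|^2$ shows that the kinetic energy changes at the rate $\int\bar p\Div V$. The internal energy changes at the opposite rate.
\end{proof}

\section{Rough Solutions and Continuation Criteria}\label{sec cont}

\subsection{Unconditional Well-posedness}
Fix $\varkappa>\varkappa_0+\frac12$. We use the following results of \cite{LL}. The constants in (F2) and (F3) are uniform as long as $A_*$ is bounded and $|\nabla q|\ge c_0>0$ on $\Gamma_t$.
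\begin{enumerate}
\item[(F1)] (Theorem 1.3.) Data in $\bbH^{2\varkappa}$ generate a solution in $C([0,T];\bbH^{2\varkappa})$ for some $T>0$, and it depends continuously on the data.
\item[(F2)] (Corollary 2.4.) For some $\nu\in(0,\frac12)$,
\[
\|\nabla q\|_{C^{1/2+\nu}}+\|v\|_{C^{1+\nu}}+\|\sigma\|_{C^{1+\nu}}\le C\|(q,v,\sigma)\|_\varkappa .
\]
\item[(F3)] (Theorem 1.5, and the remark after it for non-integer $\varkappa$.) For $t\ge t_0$,
\[
\|(q,v,\sigma)(t)\|_\varkappa\le C\exp\Big(C\int_{t_0}^tB\Big)\|(q,v,\sigma)(t_0)\|_\varkappa .
\]
\item[(F4)] (Theorem 1.4.) The solution can be continued as long as $A_*\in L^\infty_t$, $B\in L^1_t$, $|\nabla q|\ge c_0>0$ on $\Gamma_t$, and distinct parts of the boundary stay apart.
\end{enumerate}

\begin{proof}[Proof of Theorem \ref{thm wp}]
By (F2), the solution in (F1) has $A'$ and $B$ bounded on $[0,T]$, and its boundary is non-degenerate. So Lemma \ref{lem compare}(ii) applies, and we conclude by Theorems \ref{thm uni} and \ref{thm stab}.
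\end{proof}

\subsection{Lifespans of Rough Solutions}
\begin{proof}[Proof of Theorem \ref{thm cont}]
We may assume $\varepsilon_0<\nu$. All constants below are uniform for $t<T_*$.

\medskip\noindent\textbf{Step 1: Transported bounds.}
The matrix $F=\nabla X_t$ is continuous on $\overline\Omega_0$ and solves $\dot F=(\nabla v)F$. By \eqref{criterion}, $F$ and $F^{-1}$ are bounded. We have
\[
\sigma\circ X_t=\sigma(0),\qquad q\circ X_t=(\det F)^{-\beta}q(0).
\]
So $\sigma^{\pm1}$ and $\nabla\sigma$ are bounded. The velocity is bounded because $D_tv=-\sigma\nabla q$ is. Differentiating the second identity at a point of $\Gamma_0$, where $q(0)$ vanishes, gives
\[
F^{T}(\nabla q)\circ X_t=(\det F)^{-\beta}\nabla q(0).
\]
Hence $|\nabla q|\ge c_0>0$ on $\Gamma_t$.

By the H\"older bound in \eqref{criterion}, Lemma \ref{lem compare}(i) applies for all $r$ below a fixed constant. Therefore $\Lip\sigma\lesssim1$ and $b\lesssim1+\|\nabla v\|_{L^\infty}$. The solution thus satisfies \eqref{lip bounds} uniformly on the intervals $[0,T]$, $T<T_*$. Its flow is uniformly bi-Lipschitz, so distinct parts of the boundary stay apart. Moreover
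\begin{equation}\label{q dist}
q\simeq\dist(\cdot,\Gamma_t)\qquad\text{in }\Omega_t,
\end{equation}
since this holds at $t=0$. On $\Gamma_t$, the vector $N$ of Proposition \ref{prop a} equals $\nabla q$.

\medskip\noindent\textbf{Step 2: The bound for $A_*$.}
Let $t\ge T_*/2$, and let $x,x'\in\Omega_t$ be at a small distance $r$. The function $W(s)=v(s,Y_s(x))-v(s,Y_s(x'))$ satisfies $|W|\lesssim br$ and $|W'|\lesssim r^{\varepsilon_0}$. Averaging over $[t-\tau,t]$ with $\tau=r^{(1-\varepsilon_0)/2}$, we get
\[
|W(t)|\lesssim r\tau^{-1}+\tau r^{\varepsilon_0}\lesssim r^{(1+\varepsilon_0)/2}.
\]
So $A_*$ is bounded on $[0,T_*)$, with $\varepsilon_*=\varepsilon_0/2$.

\medskip\noindent\textbf{Step 3: A logarithmic estimate.}
Let $0<\tau_1<\min\{1,T_*/2\}$, let $t\ge T_*-\tau_1$, and let $Z\ge2$ be an upper bound for $\|\nabla q(t)\|_{C^{1/2+\nu}}$. For $\tau\le\tau_1$, put
\[
n(\tau)=\min\Big\{\frac1\tau\int_{t-\tau}^tb,\ Z\tau^\nu\Big\},\qquad\Sigma(t)=\sum_{j\ge0}n(2^{-j}\tau_1).
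\]
We have $n(\tau)\le2n(\tau')$ for $\tau\le\tau'\le2\tau$. Hence $\sum_{j\ge0}n(2^{-j}\tau)\le2\Sigma$ for every $\tau\le\tau_1$. We claim that
\begin{equation}\label{log}
\|\nabla q(t)\|_{\tC}\le C\big(\Sigma(t)+\tau_1^{-1}\big),
\end{equation}
with $C$ independent of $\tau_1$ and $Z$. Below, $J=[t-\tau,t]$.

First let $x_0,x_0'\in\Gamma_t$ with $|x_0-x_0'|=\tau^2\le\tau_1^2$. By \eqref{N diff} and the H\"older bound,
\begin{equation}\label{log bdry}
|\nabla q(x_0)-\nabla q(x_0')|\lesssim\min\{\omega_J,\ Z\tau^{1+2\nu}\}\le\tau n(\tau)\lesssim|x_0-x_0'|^{1/2}\,\Sigma .
\end{equation}

Next let $x\in\Omega_t$, let $x_0$ be a nearest boundary point, and suppose that $D=|x-x_0|\le\tau_1^2$. Take a standard mollifier $\psi_\ell$ supported in $B(0,\ell)$. For $\ell\le D$, put
\[
g_\ell=(\psi_\ell*\nabla q)(x),\qquad\tau=\ell D^{-1/2}\le\tau_1 .
\]
Write $\nabla q=\nabla(q-q_J)+(\nabla q_J-G_J)+G_J$, and move the derivative in the first term onto $\psi_\ell$. Since $q\lesssim D$ on $B(x,\ell)$, Lemma \ref{lem avg} gives
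\begin{equation}\label{g G}
|g_\ell-G_J(x)|+|g_{\ell/2}-G_J(x)|\lesssim\omega_J\Big(\frac D\ell+1+\frac{\ell}{\tau^{2}}\Big)\lesssim D^{1/2}\,\frac{\omega_J}\tau .
\end{equation}
Also $|g_\ell-g_{\ell/2}|\lesssim Z\ell^{1/2+\nu}\le D^{1/2}Z\tau^\nu$, because $\ell\le D$ and $\ell\le\tau$. Therefore
\[
|g_\ell-g_{\ell/2}|\lesssim D^{1/2}n(\tau).
\]
For $\ell=D$ we have $\tau=D^{1/2}$. In this case \eqref{g G}, the Lipschitz bound for $G_J$, and \eqref{N G} give $|g_D-\nabla q(x_0)|\lesssim\omega_J$. The same quantity is $O(ZD^{1/2+\nu})$, so it is $O(D^{1/2}n(\tau))$. Summing over $\ell=2^{-j}D$, we obtain
\begin{equation}\label{log int}
|\nabla q(x)-\nabla q(x_0)|\lesssim D^{1/2}\,\Sigma .
\end{equation}

Finally, take any $x,x'\in\Omega_t$, at distances $D$ and $D'$ from $\Gamma_t$, and put
\[
L=D^{1/2}+D'^{1/2}+|x-x'|^{1/2}.
\]
If $L\le\tau_1$, then \eqref{log bdry} and \eqref{log int} give $|\nabla q(x)-\nabla q(x')|\lesssim L\Sigma$. If $L>\tau_1$, the boundedness of $\nabla q$ gives the bound $CL/\tau_1$. By \eqref{q dist}, this proves \eqref{log}.

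\medskip\noindent\textbf{Step 4: Conclusion.}
Let $t_0=T_*-\tau_1$ and $t_0<T<T_*$. By (F2), we may use
\[
Z=2+C\sup_{t_0\le t\le T}\|(q,v,\sigma)(t)\|_\varkappa<\infty
\]
in Step 3, for all $t\in[t_0,T]$. The terms of $\Sigma$ with $\tau<Z^{-1/\nu}$ add up to $O(1)$. There are $O(\log Z)$ other terms. By Fubini's theorem, the integral of each of them over $[t_0,T]$ is at most
\[
\epsilon_1=\int_{T_*-2\tau_1}^{T_*}b .
\]
Thus \eqref{log} and Step 1 give $\int_{t_0}^TB\le C+C\epsilon_1\log Z$. By (F3),
\[
\log Z\le C+\log\big(2+\|(q,v,\sigma)(t_0)\|_\varkappa\big)+C\epsilon_1\log Z,
\]
where $C$ does not depend on $\tau_1$ or $T$. Fix $\tau_1$ so small that $C\epsilon_1\le\frac12$. Then $Z$ stays bounded as $T\to T_*$, and so $B\in L^1(0,T_*)$. Together with Steps 1 and 2, this verifies all the hypotheses of (F4).
\end{proof}

\end{document}
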